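\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Threshold dynamics at a minimal mass soliton]{Threshold Dynamics at the Minimal Mass Soliton of a Saturated Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on the line with the saturated nonlinearity $|u|^6u/(1+|u|^4)$. Marzuola, Raynor and Simpson modelled small perturbations of its minimal mass soliton by a system of ODEs, and observed two outcomes numerically. We classify all $H^1$ solutions whose mass is at most the minimal mass $M_*$. Up to symmetries, exactly three fail to scatter in both time directions: the soliton, a solution which converges to it at the rate $t^{-2}$, and the time reversal of that solution. Slightly above $M_*$, we prove that every solution either scatters or is trapped near the soliton. Below $M_*$, we show that the maximal scattering size under the action of the soliton is asymptotic to an explicit multiple of $(M_*-M)^{-1/4}$. No symmetry of the data and no spectral hypothesis is assumed.
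\end{abstract}

\maketitle

\section{Introduction}

Our subject is the Cauchy problem in $H^1(\R)$ for the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+u_{xx}+g(|u|^2)u=0,\qquad g(s)=\frac{s^3}{1+s^2}.
\end{equation}
The nonlinearity is septic at small amplitude and cubic at large amplitude. All solutions are global. We say that $u$ \emph{scatters} as $t\to\pm\infty$ if $e^{-it\partial_x^2}u(t)$ has a limit in $H^1$.

For each $\omega>0$ there is a soliton $e^{i\omega t}\phi_\omega$, where $\phi_\omega$ is the unique positive, even, decaying solution of
\begin{equation}\label{sol}
\partial_x^2\phi_\omega-\omega\phi_\omega+g(\phi_\omega^2)\phi_\omega=0,
\end{equation}
see \cite{BL}. It is stable where its mass $M_\omega=\int\phi_\omega^2$ increases with $\omega$ and unstable where the mass decreases \cite{GSS}. The mass has a positive minimum $M_*$. We will prove that this minimum is attained at a single frequency $\omega_*$, and that $M_*'':=\partial_\omega^2M_\omega|_{\omega_*}>0$. We write $\phi=\phi_{\omega_*}$ and $\phi_j=\partial_\omega^j\phi_\omega|_{\omega_*}$, and set
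\begin{equation}\label{consts}
A=\int_\R\phi^{-2}\Big(\int_{-\infty}^x\phi\phi_1\Big)^2dx,\qquad \kappa=\frac{M_*''}{4A}.
\end{equation}

Pelinovsky, Afanasjev and Kivshar \cite{PAK} formally derived a Newton equation for the frequency near a soliton of minimal mass. Comech and Pelinovsky \cite{CP} proved that such a soliton is unstable through nonlinear effects alone; see also \cite{Oh,Ma}. Marzuola, Raynor and Simpson \cite{MRS} truncated the modulation equations at second order and integrated them numerically for \eqref{nls}. They saw oscillation for data above the minimal mass. Below it they saw a drift down the unstable branch, which they expected to end in dispersion. They conjectured that solutions which do not disperse converge to the stable branch.

The closest later result that we know is due to Cuccagna and Maeda \cite{CM}. For radial solutions in $\R^3$, and under spectral hypotheses, they justified the oscillations on time intervals of arbitrary polynomial length. Also in $\R^3$, Marzuola \cite{Mz} constructed solutions consisting of a minimal mass soliton and radiation. These works do not determine what happens to a solution after it leaves the soliton, or which solutions of mass $M_*$ converge to it.

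Such questions have been answered for \emph{linearly} unstable ground states. Threshold solutions were classified by Duyckaerts and Merle \cite{DM} and Duyckaerts and Roudenko \cite{DR}. Nakanishi and Schlag \cite{NS} proved a one-pass theorem, and a logarithmic law for the scattering size was found in \cite{DM2}. For the cubic-quintic equation, see \cite{KOPV,KMV,AM}. These arguments rest on the virial identity and, near the ground state, on an exponentially growing mode. At the minimal mass there is no such mode. Moreover, as observed in \cite{KOPV}, for competing nonlinearities the virial can vanish on functions which are not solitons.

The purpose of this paper is to answer these questions for \eqref{nls}. The mass $M$, energy $E$ and momentum $\PP$ are defined in Section \ref{s:setup}. By \emph{symmetries} we mean translations in space and time, phase rotations and Galilean boosts.

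\begin{thm}\label{t:class}
There is an even solution $W$ of \eqref{nls} with mass $M_*$ which scatters as $t\to-\infty$ and satisfies
\begin{equation}\label{Wasym}
\norm{W(t)-e^{i(\omega_*t+6/(\kappa t))}\phi_{\omega_*-6/(\kappa t^2)}}_{H^1}=O(t^{-3})\qquad(t\to+\infty).
\end{equation}
Every $H^1$ solution with $M(u)\le M_*$ scatters in both time directions, unless it is, up to symmetries, one of
\[
e^{i\omega_*t}\phi,\qquad W(t),\qquad \overline{W(-t)}.
\]
\end{thm}

There is no restriction on the energy in Theorem \ref{t:class}. To go above the minimal mass, let $\OO=\{e^{i\theta}\phi(\cdot-y):\theta,y\in\R\}$ and $d(u)=\operatorname{dist}_{L^2}(u,\OO)$.

\begin{thm}\label{t:above}
Given $\Lambda>0$ and a sufficiently small $\eta>0$, there are $\eta',\delta>0$ such that the following hold whenever $\norm{u(0)}_{H^1}\le\Lambda$, $\PP(u)=0$ and $M(u)\le M_*+\delta$.
\begin{enumerate}
\item If $d(u(t))\le\eta'$ at two times, then $d(u(t))<\eta$ at all times between them.
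\item Either $u$ scatters as $t\to+\infty$, or $d(u(t))<\eta$ for all large $t$. In the second case, with an absolute constant $C$,
\begin{equation}\label{meansq}
\limsup_{T\to\infty}\frac1T\int_0^T\big(\norm{u(t)}_{L^\infty}-\phi(0)\big)^2dt\le C\,(M(u)-M_*).
\end{equation}
\end{enumerate}
\end{thm}

The solitons near $\phi$ show that the order of \eqref{meansq} is optimal. Our last result measures how long a solution below the minimal mass can imitate the soliton. Let $S=E+\omega_*M$ be the action, and put
\[
\Sigma(\epsilon)=\sup\Big\{\int_\R\norm{u(t)}_{L^\infty}^6dt\ :\ M(u)=M_*-\epsilon,\ S(u)\le S(\phi)\Big\}.
\]

\begin{thm}\label{t:life}
We have
\[
\lim_{\epsilon\to0^+}\epsilon^{1/4}\,\Sigma(\epsilon)=\frac{\Gamma(1/4)^2}{\sqrt\pi}\,\phi(0)^6A^{1/2}\Big(\frac{6}{M_*''}\Big)^{1/4}.
\]
\end{thm}

In place of the virial identity we use a monotonicity formula whose weight is a function of the mass to the left of a point. A linear function gives the one-dimensional interaction Morawetz identity of \cite{PV,CGT}. We choose the function so that the right side of the identity is stationary at $\phi$, and we prove that $0$ and $\phi$ are its global minima. This controls the solution away from the soliton. Near the soliton we use the coordinates of \cite{CP,MRS}, and keep the continuous spectrum.

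Section \ref{s:setup} fixes notation. Section \ref{s:mono} derives the monotonicity formula, and Section \ref{s:ode} derives the ODEs with error terms. The theorems are proved in Section \ref{s:res}, and Section \ref{s:concl} discusses what remains open. An appendix verifies some elementary inequalities for $g$. None of the numerical values computed in \cite{MRS} is used.

\section{Definitions and Setup}\label{s:setup}

Let
\[
G(s)=\int_0^sg=\frac{s^2-\log(1+s^2)}2,\qquad \Pi(s)=sg(s)-G(s),\qquad K(s)=\frac{2\Pi(s)}{s^3}.
\]
The conserved quantities are
\[
M(u)=\int|u|^2,\qquad E(u)=\int|u_x|^2-G(|u|^2),\qquad \PP(u)=\Im\int\bar uu_x .
\]
Since $G(s)\le s^2/2$, the mass and energy bound $\norm{u(t)}_{H^1}$ for all $t$. We use the standard local theory, including continuous dependence and persistence of regularity \cite{Caz}. We discard the zero solution. A boost makes $\PP(u)=0$. It does not increase $E$, and it changes neither $M$ nor $\norm{u(t)}_{L^\infty}$.

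Because $\norm{g(|u|^2)u}_{H^1}\lesssim\norm u_{L^\infty}^6\norm u_{H^1}$, Duhamel's formula shows that
\begin{equation}\label{crit}
\int_0^\infty\norm{u(t)}_{L^\infty}^6dt<\infty\quad\Longrightarrow\quad u\text{ scatters as }t\to+\infty.
\end{equation}
For smooth solutions, the density $\rho=|u|^2$ and the current $j=2\Im(\bar uu_x)$ satisfy
\begin{equation}\label{local}
\rho_t+j_x=0,\quad j_t+\big(4|u_x|^2-\rho_{xx}-2\Pi(\rho)\big)_x=0,\quad 4\rho|u_x|^2=\rho_x^2+j^2.
\end{equation}

\subsection{The Soliton Curve}

Equation \eqref{sol} has the first integral $(\partial_x\phi_\omega)^2=\omega\phi_\omega^2-G(\phi_\omega^2)$. Thus $s_\omega=\phi_\omega(0)^2$ solves $G(s)/s=\omega$. As $(G/s)'=sK/2>0$, we have $\partial_\omega s_\omega>0$. Write $\phi_\omega^2=R_\omega(m)$, where $m=\int_0^x\phi_\omega^2$. Then
\begin{equation}\label{Req}
R_\omega'^2=4\Big(\omega-\frac{G(R_\omega)}{R_\omega}\Big),\qquad R_\omega''=-K(R_\omega)R_\omega,\qquad R_\omega(\pm M_\omega/2)=0.
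\end{equation}
Integrating the first equation gives
\begin{equation}\label{timemap}
M_\omega=2\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{\bar K(s_\omega\sin\vartheta)}},\qquad \bar K(s)=\frac{4(\omega-G(s)/s)}{s_\omega^2-s^2}.
\end{equation}
Here $\bar K(s)$ is the average of $K(t)$ over $[s,s_\omega]$ with respect to $t\,dt$. Since $K$ tends to zero at $0$ and at $\infty$, we have $M_\omega\to\infty$ at both ends of the curve. For now, let $\omega_*$ be any global minimum point.

Put $k(\sigma)=K(e^\sigma)$ and $U=k+k'/3$. The following lemma contains the quantitative information that we need about $g$. It is proved in Appendix \ref{s:app}.

\begin{lem}\label{l:elem}
\begin{enumerate}
\item $0<U,k\le\sqrt5/3<0.746$ and $|U'|\le\sqrt2/3$. The function $k'$ changes sign exactly once, from positive to negative.
\item $k''+3(k-0.542)\le0$ on $\R$.
\item If $k'(\log s)\le0$, then $\Pi(s)/(2G(s))<1.18$.
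\item $(\pi/M_*)^2>0.665$.
\end{enumerate}
\end{lem}

\subsection{The Discrete Spectral Subspace}\label{s:lin}

We write $\inner\cdot\cdot$ for the real $L^2$ product and $\norm\cdot$ for the $H^1$ norm. For $r=r_1+ir_2$, let
\begin{gather*}
L_-=-\partial_x^2+\omega_*-g(\phi^2),\qquad L_+=L_--2g'(\phi^2)\phi^2,\\
Hr=L_+r_1+iL_-r_2,\qquad \LL=-iH .
\end{gather*}
By Sturm's theory, $L_-\ge0$ has kernel $\R\phi$, while $L_+$ has kernel $\R\phi_x$ and one negative eigenvalue. Also $L_+\phi_1=-\phi$, $L_-(x\phi)=-2\phi_x$, and $\inner\phi{\phi_1}=0$ by minimality.

As in \cite{CP}, there are therefore smooth, even, exponentially decaying functions with $L_-\alpha=\phi_1$ and $L_+\beta=-\alpha$. Solving $-(\phi^2(\alpha/\phi)_x)_x=\phi\phi_1$, we find
\[
\inner\beta\phi=\inner\alpha{\phi_1}=\inner{L_-\alpha}\alpha=A>0.
\]
Adding a multiple of $(\phi,\phi_1)$ to $(\alpha,\beta)$, we arrange that $\inner\alpha\beta=0$. Every $r\in H^1$ can then be written uniquely as
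\begin{equation}\label{dec}
r=\lambda\phi_1+\nu\beta+\sigma\phi_x+i(\gamma\phi+b\alpha+p\,x\phi)+z,
\end{equation}
where $z$ belongs to
\[
Z=\{z_1+iz_2\in H^1:\ z_1\perp\phi,\alpha,x\phi;\ \ z_2\perp\phi_1,\beta,\phi_x\}.
\]
In particular, $A\lambda=\inner{r_1}\alpha$, $A\nu=\inner{r_1}\phi$, $Ab=\inner{r_2}{\phi_1}$ and $A\gamma=\inner{r_2}\beta$. The projection $P_Z$ commutes with $\LL$, and
\begin{equation}\label{Lact}
\LL r=b\phi_1-2p\phi_x+i(\lambda\phi+\nu\alpha)+\LL z .
\end{equation}

We recall the coercivity argument of \cite{We}. If $z_2\ne0$, then $\inner{L_-z_2}{z_2}>0$, because $z_2\perp\beta$ and $\inner\beta\phi\neq0$. Suppose that $z_1\ne0$ and $\inner{L_+z_1}{z_1}\le0$. Then $L_+$ is nonpositive on the three-dimensional span of $z_1,\phi_1,\phi_x$, which is impossible. Since the potentials decay, weak compactness gives
\begin{equation}\label{coer}
\inner{Hz}z\gtrsim\norm z^2\qquad(z\in Z).
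\end{equation}
The group $e^{t\LL}$ conserves this form, so it is uniformly bounded on $Z$.

\section{Derivation of the Monotonicity Formula}\label{s:mono}

\subsection{The Weight}

Let $a=M_*/2$, $R=R_{\omega_*}$ and $\psi=\partial_\omega R_\omega|_{\omega_*}$. The function $sK(s)$ is smooth on $\R$. Hence $R$ and $\psi$ are smooth and even on $[-a,a]$, and $R$ has simple zeros at $\pm a$. Since $\partial_\omega M_\omega=0$ at $\omega_*$, we have $\psi(\pm a)=0$.

Both $\psi$ and $R'$ solve the linearization of the second equation in \eqref{Req}, so
\begin{equation}\label{wron}
\psi'R'-\psi R''=\psi(0)R(0)K(R(0))>0.
\end{equation}
Thus $\psi/R'$ increases to zero on $(0,a]$, and $\psi>0$ on $(-a,a)$. It follows that $q=\psi/R$ is smooth and positive on $[-a,a]$. We rescale $\psi$ so that
\[
\EE f:=\int_{-a}^af\,qR^2\,dm
\]
satisfies $\EE1=1$. In this section $\sigma=\log R(m)$. The equations for $R$ and $\psi$ give
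\begin{equation}\label{qeq}
(R^2q')'=-k'(\sigma)\,qR^2,\qquad\text{and hence}\qquad \EE k'(\sigma)=0.
\end{equation}

By Lemma \ref{l:elem}(1), $k'(\sigma)$ must be first negative and then positive as $m$ runs over $[0,a)$. Since $R^2q'$ vanishes at $0$ and $a$, the function $q$ increases on $[0,a]$. Evaluating \eqref{wron} at $a$ gives $q(a)/q(0)=\Pi(R(0))/(2G(R(0)))$. Therefore, by Lemma \ref{l:elem}(3),
\begin{equation}\label{qbd}
q(0)\le q\le1.18\,q(0).
\end{equation}

We use \eqref{qbd} to compare $\EE$ with the weight $R^2$, in the manner of \cite{HS}. Let $\lambda_1=(\pi/2a)^2>0.665$. Since $\int K(R)R^2=\int R'^2\ge\lambda_1\int R^2$, we get $\EE(0.746-k(\sigma))\le1.18\,(0.746-0.665)$. Thus
\begin{equation}\label{mean}
\EE k(\sigma)>0.65 .
\end{equation}

Next, $\int R^2\xi'^2=\int(R\xi)'^2-K(R)(R\xi)^2$ for $\xi\in H^1(-a,a)$. The Dirichlet operator $-\partial_m^2-K(R)$ has ground state $R$. Its first odd eigenvalue is at least $4\lambda_1-0.746$, and its second even eigenvalue is at least $9\lambda_1-0.746$. Using \eqref{qbd}, and the fact that the mean minimizes $c\mapsto\EE(\xi-c)^2$, we obtain
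\begin{equation}\label{poin}
\EE\xi'^2\ge1.62\,\EE\xi^2\quad(\xi\text{ odd}),\qquad \EE\xi'^2\ge4.43\,\EE\xi^2\quad(\xi\text{ even},\ \EE\xi=0).
\end{equation}

Our weight and its primitive are
\[
w=\frac{\psi}{R^2}=\frac qR,\qquad \Omega(m)=\int_0^mw .
\]
The function $\Omega$ has logarithmic singularities at $\pm a$, so $\Omega\in L^2(-a,a)$.

\subsection{Positivity}

For nonzero $v\ge0$ in $H^1$ with compact support in $(-a,a)$, define
\[
V(v)=\int_{-a}^a\Big(\frac89wv'^2-\frac13w''v^2-wK(v^{2/3})v^2\Big)dm .
\]
Write $v=R^{3/2}F$ and $\bar F=\EE F$.

\begin{prop}\label{p:pos}
With absolute constants,
\[
V(v)\gtrsim\begin{cases}\EE F^2+\sup v^2,&\bar F\le1/2,\\ \EE(F-1)^2+\sup(v-R^{3/2})^2,&\bar F\ge1/2.\end{cases}
\]
\end{prop}

\begin{proof}
By \eqref{Req} and \eqref{qeq},
\[
-\tfrac89R^{3/2}\big(w(R^{3/2})'\big)'-\tfrac13w''R^3=-qRR''-\tfrac13(R^2q')'=U(\sigma)\,qR^2 .
\]
An integration by parts therefore gives
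\[
V(v)=\EE\Big[\tfrac89F'^2+U(\sigma)F^2-\Psi(F)\Big],\qquad\Psi(F)=F^2k\big(\sigma+\tfrac23\log F\big).
\]
We have $\Psi'(F)=2FU(\sigma+\frac23\log F)$ and $\frac12\Psi''\le\sup(U+\frac23U')<1.06$. Put
\begin{gather*}
\xi=F-\bar F,\qquad y=\tfrac23\log\bar F,\\
D=U(\sigma)-U(\sigma+y),\qquad f(y)=\EE k(\sigma+y).
\end{gather*}
By \eqref{qeq}, $\EE U(\sigma)=f(0)$. Taylor's formula about $\bar F$ now yields
\[
V(v)\ge\tfrac89\EE\xi'^2-1.06\,\EE\xi^2+2\bar F\,\EE[\xi D]+\bar F^2\big(f(0)-f(y)\big).
\]
Split $\xi$ into its even and odd parts. Only the even part pairs with $D$. Note that $\frac89>0.88+\frac1{200}$, $0.88\cdot1.62>1.06$ and $0.88\cdot4.43-1.06>2.8$. Applying \eqref{poin} and completing the square, we get
\begin{equation}\label{Vlow}
V(v)\ge\frac{\EE F'^2}{200}+\bar F^2\Big(f(0)-f(y)-\frac{\EE D^2}{2.8}\Big).
\end{equation}
By Lemma \ref{l:elem}(1), $D^2\le\min(2y^2,5)/9$. Hence
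\begin{equation}\label{loss}
\EE D^2/2.8\le0.199\min(2y^2/5,1).
\end{equation}

It remains to bound $f(0)-f(y)$ from below. We know that $f'(0)=0$, $f(0)>0.65$ and $f''+3(f-0.542)\le0$. For $|y|\le\pi/\sqrt3$, variation of constants gives $f(y)-0.542\le(f(0)-0.542)\cos\sqrt3y$. Thus
\[
f(0)-f(y)\ge0.108\,(1-\cos\sqrt3y)\qquad(|y|\le\pi/\sqrt3).
\]
For larger $|y|$, integrate the inequality of Lemma \ref{l:elem}(2) against a positive arch of $\cos\sqrt3(\cdot-\sigma_0)$. This gives $k(\sigma_1)+k(\sigma_2)\le1.084$ whenever $|\sigma_1-\sigma_2|=\pi/\sqrt3$. Since $k$ is unimodal, the same bound holds when $|\sigma_1-\sigma_2|\ge\pi/\sqrt3$. So for $|y|\ge\pi/\sqrt3$ we have $f(0)-f(y)\ge2f(0)-1.084\ge0.216$.

The function $(1-\cos x)/x^2$ decreases on $(0,\pi]$, and $1-\cos\sqrt{7.5}>1.91$. Consequently, for all $y$,
\[
f(0)-f(y)\ge0.206\min(2y^2/5,1).
\]
With \eqref{Vlow} and \eqref{loss}, this gives $V(v)\gtrsim\EE F'^2+\min(\bar F,|\bar F-1|)^2$. The bounds on $\EE F^2$ and $\EE(F-1)^2$ follow from \eqref{poin}. For the suprema, integrate $(R^3\zeta^2)'$ from $-a$ to get $\sup R^3\zeta^2\lesssim\EE(\zeta'^2+\zeta^2)$, and take $\zeta=F$ or $\zeta=F-1$.
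\end{proof}

\subsection{The Formula}

For $u\in H^1$, define
\[
m(x)=\int_{-\infty}^x|u|^2-\frac{M(u)}2,\qquad\ell=\min\Big(1,\frac{M_*}{M(u)}\Big),\qquad n=\ell m\in[-a,a],
\]
and
\[
\II(u)=\int\Omega(n)\,j\,dx,\qquad\Delta_0(u)=\sup_x|u|^6,\qquad\Delta_1(u)=\sup_x\big(|u|^3-R(n)^{3/2}\big)^2 .
\]
Where $n=\pm a$ we have $u=0$, and we take the integrand to be zero. Since $dn=\ell\rho\,dx$,
\begin{equation}\label{Ibd}
|\II(u)|\le2\ell^{-1/2}\norm\Omega_{L^2}\norm{u_x}_{L^2}.
\end{equation}

On bounded subsets of $H^1$, the functional $\II$ is continuous for the $L^2$ topology at every $u\neq0$. Indeed, the estimate \eqref{Ibd} allows us to replace $\Omega$ by a bounded continuous function with a uniformly small error. Then $\Omega(n)\bar u$ converges strongly and $u_x$ converges weakly. In particular, $\II(u)\to0$ as $d(u)\to0$, uniformly on bounded sets.

\begin{prop}\label{p:mono}
There are $c,C,\delta_0>0$ such that every solution with $M(u)\le M_*+\delta_0$ satisfies, for $t_1<t_2$,
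\begin{equation}\label{mono}
\II(u(t_2))-\II(u(t_1))\ge\int_{t_1}^{t_2}\min\big(c\Delta_0,\ c\Delta_1-C(M(u)-M_*)_+\big)\,dt .
\end{equation}
\end{prop}

\begin{proof}
First replace $\ell$ by a slightly smaller number, so that $n$ stays in a compact subinterval of $(-a,a)$. For a smooth solution, $m_t=-j$, and the terms $j^2$ cancel when we use \eqref{local}:
\begin{align*}
\frac{d\II}{dt}&=\ell\int w(n)\big(\rho_x^2-\rho\rho_{xx}-2\rho\Pi(\rho)\big)dx\\
&=\ell\int\Big(2w(n)\rho_x^2-\frac{\ell^2}3w''(n)\rho^4-2w(n)\rho\Pi(\rho)\Big)dx=:Q(|u|).
\end{align*}
Both $\II$ and $Q$ are continuous on $H^1$ at fixed mass. Hence the integrated identity holds for all $H^1$ solutions.

Suppose that $|u|>0$ everywhere. Define $v(n(x))=\rho(x)^{3/2}$, and extend $v$ by zero. It tends to zero at the ends of the range of $n$, and $\int v'^2dn=\frac9{4\ell}\int\rho_x^2dx$. So $v\in H^1$. Changing variables,
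\[
Q=\ell^2V(v)-(1-\ell^2)\int wK(v^{2/3})v^2dn\ge\ell^2V(v)-(1-\ell^2)\,\EE F^2 .
\]
If $1-\ell$ is small, Proposition \ref{p:pos} gives $Q\ge c\Delta_0$ when $\bar F\le1/2$. When $\bar F\ge1/2$ it gives $Q\ge c\Delta_1-C(1-\ell)$. Thus
\[
Q\ge\min\big(c\Delta_0,\ c\Delta_1-C(1-\ell)\big).
\]
This extends to all $|u|$, by approximation in $H^1$ with positive functions of the same mass. Finally, let $\ell$ increase to its original value. Then $\Delta_1$ converges uniformly in $t$, and $\II$ converges by dominated convergence.
\end{proof}

Two consequences are immediate. First, apply \eqref{mono} to $e^{i\omega t}\phi_\omega$, for which $\II=0$, and evaluate the expression defining $\Delta_1$ at $x=0$. We get
\[
\big(s_\omega^{3/2}-s_{\omega_*}^{3/2}\big)^2\lesssim M_\omega-M_*\qquad\text{if }M_\omega\le M_*+\delta_0 .
\]
Hence $\omega_*$ is the only global minimum point, and $M_*''>0$.

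Second, if $M(u)<M_*$, then letting $x\to\infty$ shows that $\Delta_1\ge R(M(u)/2)^3>0$. Since $\Delta_0$ is bounded in time, \eqref{Ibd} and \eqref{mono} give $\int_\R\Delta_0\,dt<\infty$. By \eqref{crit}, \emph{every solution with $M(u)<M_*$ scatters in both directions.}

\section{Derivation of the ODEs}\label{s:ode}

Let $u$ be a solution with $\PP(u)=0$ and $M(u)=M_*-\epsilon$, where $\epsilon\ge0$. While $u$ is close to $\OO$ in $H^1$, the implicit function theorem provides $C^1$ functions $\theta,y$ such that
\[
u(t,x)=e^{i\theta(t)}(\phi+r(t))(x-y(t)),\qquad\gamma=\sigma=0\text{ in \eqref{dec}},
\]
with $\norm r$ comparable to the $H^1$ distance to $\OO$. Setting $\mu=\dot\theta-\omega_*$, we have
\begin{equation}\label{req}
r_t=\LL r-i\mu(\phi+r)+\dot y(\phi+r)_x+iN(r).
\end{equation}
Here $N=N_1+iN_2$ is the remainder after linearizing $g(|u|^2)u$ at $\phi$. It is a smooth map on $H^1$ and vanishes to second order at $0$. Moreover $\norm{N_2(r)}\lesssim\norm r\norm{r_2}$.

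Write $N(\lambda\phi_1)=\lambda^2N_0+O(\lambda^3)$. Differentiating \eqref{sol} twice in $\omega$ gives
\begin{equation}\label{phi2}
L_+\phi_2=2(N_0-\phi_1).
\end{equation}
Pairing this with $\phi_1$, we find
\begin{equation}\label{M2}
M_*''=2\norm{\phi_1}_{L^2}^2+2\inner\phi{\phi_2}=6\norm{\phi_1}_{L^2}^2-4\inner{N_0}{\phi_1}.
\end{equation}

The mass and the momentum determine two of the coordinates:
\begin{equation}\label{constr}
2A\nu=-\epsilon-\norm r_{L^2}^2,\qquad M_*p=-\PP(r).
\end{equation}
The $\gamma$ and $\sigma$ components of \eqref{req} then give
\begin{equation}\label{mu}
\mu=\lambda+O(\norm r^2),\qquad\dot y=O(\norm r^2).
\end{equation}
Put $h=|b|+\norm z$, so that $\norm{r-\lambda\phi_1}\lesssim h+\epsilon+\norm r^2$. The $\lambda$ and $b$ components of \eqref{req} are
\begin{align*}
\dot\lambda&=b+A^{-1}\inner{\mu r_2-N_2+\dot y\,\partial_xr_1}\alpha,\\
\dot b&=\nu+A^{-1}\inner{-\mu r_1+N_1+\dot y\,\partial_xr_2}{\phi_1}.
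\end{align*}
By \eqref{M2}--\eqref{mu}, they become
\begin{equation}\label{odes0}
\dot\lambda=b+O(e),\qquad\dot b=-\frac\epsilon{2A}-\kappa\lambda^2+O(e),\qquad e=\norm r(h+\epsilon)+\norm r^3 .
\end{equation}

The action controls $h$. Its quadratic part is
\[
\inner{Hr}r=-2A\lambda\nu+Ab^2+M_*p^2+\inner{Hz}z .
\]
Its cubic part at $r=\lambda\phi_1$ is $-\frac23\lambda^3\inner{N_0}{\phi_1}$. Using \eqref{M2} and \eqref{constr},
\[
S(u)-S(\phi)=Ab^2+\inner{Hz}z+\epsilon\lambda+\tfrac16M_*''\lambda^3+O(\norm r\,e).
\]
Suppose that $S(u)\le S(\phi)$. Since $\norm r\lesssim|\lambda|+h+\epsilon$ and $\epsilon\lesssim\norm r$, the bound \eqref{coer} gives, for small $\norm r$,
\[
ch^2+\lambda\big(\epsilon+\tfrac16M_*''\lambda^2\big)\le C\lambda^2(\epsilon+\lambda^2)+C\epsilon^3 .
\]
It follows that $\lambda\le C\epsilon$ and $h^2\lesssim|\lambda|(\epsilon+\lambda^2)+\epsilon^3$. In particular $\norm r\lesssim|\lambda|+\epsilon$ and $e\lesssim\norm r^{1/2}(\epsilon+\lambda^2)$. We have proved the following.

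\begin{prop}\label{p:ode}
Let $\PP(u)=0$, $M(u)=M_*-\epsilon\le M_*$ and $S(u)\le S(\phi)$. As long as $\norm r$ is small,
\begin{equation}\label{odes}
\dot b=-\big(1+O(\norm r^{1/2})\big)\Big(\frac\epsilon{2A}+\kappa\lambda^2\Big),\qquad\dot\lambda=b+O\big(\norm r^{1/2}|\dot b|\big),
\end{equation}
and
\begin{equation}\label{sizes}
\lambda\le C\epsilon,\qquad\norm r\lesssim|\lambda|+\epsilon,\qquad b^2+\norm z^2\lesssim|\lambda|(\epsilon+\lambda^2)+\epsilon^3 .
\end{equation}
\end{prop}

Without its error terms, \eqref{odes} is the Newton equation of \cite{PAK,CM}.

\section{Global Results}\label{s:res}

\subsection{Scattering or Trapping}

We prove Theorem \ref{t:above}. In this subsection, solutions satisfy the hypotheses of that theorem, and constants may depend on $\Lambda$.

The solutions are uniformly bounded in $H^1$, so the flow is Lipschitz in $L^2$ for unit times. In particular,
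\begin{equation}\label{dlip}
d(u(t))\le Cd(u(s))\qquad(|t-s|\le1).
\end{equation}
Also $u_t$ is bounded in $H^{-1}$, so $u$ is uniformly H\"older continuous with values in $L^2\cap L^\infty$. Hence the functions $\Delta_1(u(t))$ are uniformly equicontinuous. Evaluating at a point where $m=0$, and at a maximum of $|u|$, we also see that
\begin{equation}\label{amp}
\big(\norm u_{L^\infty}^3-\phi(0)^3\big)^2\le\Delta_1(u).
\end{equation}

\begin{lem}\label{l:gain}
For each $\eta>0$ there are $\delta,c_\eta>0$ such that, if $M(u)\le M_*+\delta$ and $d(u(t))\ge\eta$, then
\[
\II(u(t+1))-\II(u(t))\ge c_\eta\int_t^{t+1}\Delta_0\,ds .
\]
\end{lem}

\begin{proof}
Take $t=0$. We claim that $\max_{[0,1]}\Delta_1\ge\eta_1$ for some $\eta_1>0$, provided $\delta$ is small. Otherwise there are solutions $u_k$ with $\limsup M(u_k)\le M_*$, $d(u_k(0))\ge\eta$ and $\max_{[0,1]}\Delta_1(u_k)\to0$. Letting $x\to\infty$ in $\Delta_1$ shows that $M(u_k)\to M_*$.

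Translate so that $n_k(0,0)=0$. Since $\partial_xn_k=R(n_k)+o(1)$ uniformly, $n_k(0,\cdot)$ converges locally uniformly to $m_*(x)=\int_0^x\phi^2$. Thus $|u_k(0)|\to\phi$ locally uniformly, and also in $L^2$ because the masses converge. A subsequence of $u_k(0)$ therefore converges in $L^2$ and weakly in $H^1$. The solutions converge in $C([0,1];L^2\cap L^\infty)$ to a solution $u$ with $M(u)=M_*$, $\PP(u)=0$ and $\Delta_1(u(t))=0$.

The last identity means that $m(t,x)=m_*(x-y(t))$ for some $y(t)$. Integrating $m_t=-j$ in $x$ and $t$, and using $\PP(u)=0$, shows that $y$ is constant. Then $j=0$, so $u(0)\in\OO$. This contradiction proves the claim.

We may take $\eta_1$ so small that $\Delta_1\le\eta_1$ implies $\Delta_0\ge\phi(0)^6/2$. If $\Delta_1\ge\eta_1/2$ on $[0,1]$ and $\delta$ is small, the integrand in \eqref{mono} is at least $c_\eta\Delta_0$. If not, equicontinuity gives an interval, of length bounded below, on which $\eta_1/2\le\Delta_1\le\eta_1$. Its contribution to \eqref{mono} is bounded below by a positive constant, while the rest contributes at least $-C\delta$. Since $\Delta_0$ is bounded, the lemma follows.
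\end{proof}

Choose $\eta$ so small that $d(u)\le C\eta$ implies $\Delta_0(u)\ge\phi(0)^6/2$, with $C$ as in \eqref{dlip}. Suppose that part (1) fails. Then there are $t_1<t_0<t_2$ such that $d=\eta'$ at $t_1$ and $t_2$, $d=\eta$ at $t_0$, and $d\ge\eta'$ on $[t_1,t_2]$. Let $k$ be the least integer with $t_1+k>t_2$.

If $\delta$ is small in terms of $\eta'$, Lemma \ref{l:gain} shows that $\II$ increases over each of the $k$ unit intervals from $t_1$ to $t_1+k$. On the interval containing $t_0$ we have $\eta/C\le d\le C\eta$. There the increase is at least $c_{\eta/C}\phi(0)^6/2$, which does not depend on $\eta'$. But $d\le C\eta'$ at $t_1$ and at $t_1+k$, so $\II$ is $o(1)$ at both times as $\eta'\to0$. For small $\eta'$ this is a contradiction, and (1) is proved.

If $d(u(t))\ge\eta'$ for all $t\ge t_0$, then summing Lemma \ref{l:gain} and using \eqref{Ibd} gives
\begin{equation}\label{outer}
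\int_{t_0}^\infty\norm{u(t)}_{L^\infty}^6dt\le C(\Lambda,\eta'),
\end{equation}
so $u$ scatters. If there is no such $t_0$, then (1) gives $d<\eta$ for all large $t$. In that case $M(u)\ge M_*$, since $u$ does not scatter. Also $\Delta_0\ge\phi(0)^6/2$ for large $t$, so $\Delta_1\lesssim\Delta_0$ with an absolute constant. By \eqref{mono}, for large $T$,
\begin{equation}\label{inner}
\int_T^{T'}\Delta_1\,dt\le C(\Lambda)+C\,(M(u)-M_*)(T'-T),
\end{equation}
where the second constant is absolute. With \eqref{amp}, this gives \eqref{meansq}. Theorem \ref{t:above} is proved. \qed

\subsection{Convergence in the Energy Space}\label{s:h1}

Let $M(u)=M_*$ and $\PP(u)=0$, and suppose that $u$ does not scatter as $t\to+\infty$. Theorem \ref{t:above} applies for every small $\eta$, so $d(u(t))\to0$. Hence $\Delta_1\to0$, and $\int^\infty\Delta_1\,dt<\infty$ by \eqref{inner}. We must exclude the possibility that energy escapes to high frequencies while carrying no mass. We use the double Duhamel method, as in \cite{Tao}.

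For large $t$, let $x(t)$ be the zero of $m(t,\cdot)$. Then $m(t,x(t)+\cdot)\to m_*$ locally uniformly. Together with the H\"older continuity of $u$, this gives
\begin{equation}\label{xlip}
|x(t)-x(s)|\le C_0(1+|t-s|).
\end{equation}
On the interval around $x(t)$ where $R(m)^3\ge4\Delta_1$, we have $m_x\ge R(m)/2$. By comparison, $R(m)\le\phi^2((x-x(t))/2)$ there. Since $\rho^3\le2R(m)^3+2\Delta_1$, it follows that, for all $x$,
\[
\rho^3\lesssim\chi_t(x)+\Delta_1(u(t)),\qquad\chi_t(x)=e^{-c|x-x(t)|}.
\]
We can therefore write $\partial_x(g(\rho)u)=\chi_tf_1+f_2$, with $f_1\in L^\infty_tL^2_x$ and $\norm{f_2(t)}_{L^2}\lesssim\Delta_1$.

Let $P_N$ be a smooth Fourier cutoff to high frequencies. Its symbol is a function of $\xi/N$ which equals $0$ for $|\xi|\le N$ and $1$ for $|\xi|\ge2N$. For $N\ge4C_0$ we claim that
\begin{equation}\label{kernel}
\norm{\chi_{s'}e^{i(s'-s)\partial_x^2}P_N^2\chi_s}_{L^2\to L^2}\lesssim(1+N|s'-s|)^{-3}.
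\end{equation}
Put $\tau=|s'-s|$. We may assume that $N\tau\ge4C_0$, so that $|x(s')-x(s)|\le N\tau/2$. The part of each weight at distance more than $N\tau/4$ from its center is $O(e^{-cN\tau/4})$. For the remaining parts, we need the convolution kernel only at points $|x|\le N\tau$. There the derivative of the phase is at least $\tau|\xi|$ in absolute value. Three integrations by parts bound the kernel by $C\int_N^\infty(\tau\xi^2)^{-3}d\xi\lesssim(N\tau)^{-3}$. The Hilbert--Schmidt norm then gives \eqref{kernel}.

Let $T\le t\le T'$ and $X=P_Nu_x(t)$. Duhamel's formula from $T$ gives $X=X_1+X_2$, and from $T'$ it gives $X=X_1'+X_2'+X_3'$. Here $X_1$ and $X_1'$ are the integrals of $\chi_sf_1$ over $[T,t]$ and $[t,T']$, the last term is $X_3'=e^{i(t-T')\partial_x^2}P_Nu_x(T')$, and
\[
\norm{X_2}_{L^2}+\norm{X_2'}_{L^2}\lesssim\varepsilon:=\norm{P_Nu_x(T)}_{L^2}+\int_T^\infty\Delta_1\,ds .
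\]
By \eqref{kernel}, $|\inner{X_1}{X_1'}|\lesssim N^{-2}$. Also $X_3'\rightharpoonup0$ as $T'\to\infty$. This follows by testing against a Schwartz function and using $d(u(T'))\to0$, $\phi\in L^1$ and the dispersive estimate. Since $X_1=X-X_2$ is bounded and independent of $T'$, letting $T'\to\infty$ gives
\[
\norm X_{L^2}^2=\inner{X_2}X+\inner{X_1}{X_1'+X_2'+X_3'}\lesssim\varepsilon+N^{-2}.
\]
Choosing first $T$ and then $N$ large makes this small, uniformly in $t\ge T$. Hence
\begin{equation}\label{H1conv}
\operatorname{dist}_{H^1}(u(t),\OO)\to0,\qquad\text{and so}\qquad S(u)=S(\phi).
\end{equation}

\subsection{The Threshold Solution}

We now prove Theorem \ref{t:class}. The case $M(u)<M_*$ was settled in Section \ref{s:mono}. Let $u$ be as in Section \ref{s:h1}, and assume that it is not a soliton. Proposition \ref{p:ode} applies for large $t$, with $\epsilon=0$.

\subsubsection*{Step 1: the rate}
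By \eqref{sizes}, $\lambda<0$, since $\lambda=0$ would force $r=0$. By \eqref{odes}, $b$ decreases to $0$. Let $B(t)=\int_t^\infty b$. Integrating the equation for $\lambda$ shows that $B$ is finite and that $-\lambda=B+o(b)$. As $b\lesssim|\lambda|$, we get $|\lambda|=(1+o(1))B$. Thus $\ddot B=(\kappa+o(1))B^2$, with $\dot B<0$ and $B,\dot B\to0$. It follows that $\dot B^2=(2\kappa/3+o(1))B^3$ and $B=(6/\kappa+o(1))t^{-2}$. By \eqref{mu} and \eqref{sizes},
\begin{equation}\label{rates}
\begin{gathered}
\lambda=-(6/\kappa+o(1))t^{-2},\qquad\norm r+|\mu|\lesssim t^{-2},\\
|b|+\norm z\lesssim t^{-3},\qquad|\dot y|\lesssim t^{-4}.
\end{gathered}
\end{equation}

\subsubsection*{Step 2: evenness}
Translate so that $y(t)\to0$, and write $e^{-i\theta}u=\phi+\tilde r$. Then $\norm{\tilde r}\lesssim t^{-2}$, and $\tilde r$ solves \eqref{req} without the term containing $\dot y$. Its odd part $r_o=\sigma\phi_x+ip\,x\phi+z_o$ satisfies
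\[
\partial_tr_o=\LL r_o+f,\qquad\norm f\lesssim t^{-2}\norm{r_o}.
\]
Even functions have zero momentum, so $M_*|p|=|\PP(\tilde r)|\lesssim t^{-2}\norm{r_o}$. By \eqref{Lact}, $\dot\sigma=-2p+O(\norm f)$. Integrating the equations for $\sigma$ and $z_o$ from infinity, with $e^{t\LL}$ bounded on $Z$, we obtain
\[
\norm{r_o(t)}\lesssim t^{-1}\sup_{s\ge t}\norm{r_o(s)}.
\]
Hence $r_o=0$ for large $t$, and $u$ is even.

\subsubsection*{Step 3: the reduced system}
For even solutions of mass $M_*$ near $\OO$ we have $y=p=0$. The $\gamma$ component of \eqref{req} and the first equation in \eqref{constr} determine $\mu$ and $\nu$ as smooth functions of $(\lambda,b,z)$. The equation for $z$ is
\[
\dot z=\LL z+P_Z\big(-i\mu r+iN(r)\big).
\]
By \eqref{phi2}, the coefficient of $\lambda^2$ in its nonlinear part is $-\LL\zeta$, where $\zeta=\frac12P_Z\phi_2$ is real. Set $\tilde z=z-\lambda^2\zeta$. Modulo the phase, \eqref{nls} is then equivalent to
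\begin{equation}\label{red}
\dot\lambda=b+E_1,\qquad\dot b=-\kappa\lambda^2+E_2,\qquad\dot{\tilde z}=\LL\tilde z+E_3 .
\end{equation}
The $E_j$ are smooth functions of $(\lambda,b,\tilde z)$ near the origin of $\R^2\times Z_{\rm even}$, with values in $\R$, $\R$ and $Z_{\rm even}$. They vanish to second order, and none contains a $\lambda^2$ term. The function $E_2$ is invariant under $r\mapsto\bar r$, so it contains no $\lambda b$ term either.

Consequently, if $|\lambda|\lesssim t^{-2}$, $|b|\lesssim t^{-3}$ and $\norm{\tilde z}\lesssim t^{-k}$ with $3\le k\le4$, then
\begin{equation}\label{Ebd}
\begin{gathered}
|E_1|+\norm{E_3}\lesssim t^{-5},\qquad|E_2|\lesssim t^{-2-k},\\
\partial_\lambda E_j=O(t^{-3}),\qquad\partial_bE_j,\ \partial_{\tilde z}E_j=O(t^{-2}).
\end{gathered}
\end{equation}

For our solution $u$, \eqref{rates} and integration of the third equation from infinity give $\norm{\tilde z}\lesssim t^{-4}$. Then
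\[
\frac d{dt}\Big(\frac{b^2}2+\frac{\kappa\lambda^3}3\Big)=bE_2+\kappa\lambda^2E_1=O(t^{-9}).
\]
Hence $b=\sqrt{2\kappa/3}\,|\lambda|^{3/2}(1+O(t^{-2}))$ and $\frac d{dt}|\lambda|^{-1/2}=\sqrt{\kappa/6}+O(t^{-2})$. After a translation in time,
\begin{equation}\label{fine}
\tilde\lambda:=\lambda+\frac6{\kappa t^2}=O(t^{-4}),\qquad\tilde b:=b-\frac{12}{\kappa t^3}=O(t^{-5}),\qquad\norm{\tilde z}=O(t^{-4}).
\end{equation}

\subsubsection*{Step 4: existence and uniqueness}
In the new variables, the first two equations of \eqref{red} read
\[
\dot{\tilde\lambda}=\tilde b+E_1,\qquad\dot{\tilde b}=12t^{-2}\tilde\lambda+\tilde E_2,\qquad\tilde E_2=E_2-\kappa\tilde\lambda^2 .
\]
Consider the closed unit ball of continuous functions on $[T,\infty)$ for the norm
\[
\sup_{t\ge T}\big(t^{13/4}|\tilde\lambda|+t^{17/4}|\tilde b|+t^{15/4}\norm{\tilde z}\big).
\]
The homogeneous solutions $\tilde\lambda=t^4$ and $\tilde\lambda=t^{-3}$ have infinite norm. So in this ball \eqref{red} is equivalent to
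\begin{align*}
3\tilde\lambda+t\tilde b&=-t^4\int_t^\infty s^{-4}(3E_1+s\tilde E_2)\,ds,\\
4\tilde\lambda-t\tilde b&=-t^{-3}\int_t^\infty s^3(4E_1-s\tilde E_2)\,ds,\\
\tilde z&=-\int_t^\infty e^{(t-s)\LL}E_3\,ds .
\end{align*}
By \eqref{Ebd} with $k=15/4$, the first two right sides are $O(t^{-15/4})$ and the third is $O(t^{-4})$. Thus the ball is mapped into the ball of radius $CT^{-1/4}$. For two points at distance $\varrho$, the differences of $E_1,\tilde E_2,E_3$ are $O(\varrho\,t^{-23/4})$. The Lipschitz constant is therefore $O(T^{-1/2})$.

For every large $T$ there is a unique fixed point. It satisfies \eqref{fine}, by \eqref{Ebd} with $k=4$. Integrating $\dot\theta=\omega_*+\mu$, we obtain an even solution $W$ of mass $M_*$, which extends to all times. Since $\mu=-6/(\kappa t^2)+O(t^{-4})$, a choice of the constant phase gives \eqref{Wasym}.

By \eqref{fine}, the coordinates of $u$ lie in the ball for large $T$. They therefore coincide with those of $W$, and $u=e^{i\theta_0}W$ for some $\theta_0$.

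If $W$ did not scatter as $t\to-\infty$, then $d(W(t))$ would tend to zero in both time directions. Theorem \ref{t:above}(1) would give $d(W(t))\equiv0$, which is false since $\lambda\neq0$. Finally, the solutions which do not scatter as $t\to-\infty$ are classified by applying the above to $\overline{u(-t)}$. Theorem \ref{t:class} is proved. \qed

\subsection{The Scattering Size}

We prove Theorem \ref{t:life}. The substitution $B=(6\epsilon/M_*'')^{1/2}s$ gives
\begin{equation}\label{Teps}
T_\epsilon:=\int_0^\infty\frac{dB}{\sqrt{\epsilon B/A+2\kappa B^3/3}}=\frac{\Gamma(1/4)^2}{2\sqrt\pi}A^{1/2}\Big(\frac6{M_*''}\Big)^{1/4}\epsilon^{-1/4}.
\end{equation}
We must show that $\Sigma(\epsilon)=(2+o(1))\phi(0)^6T_\epsilon$. Fix a small $\eta>0$.

For the upper bound, let $u$ be a solution as in the definition of $\Sigma(\epsilon)$, with $\PP(u)=0$. Such solutions are uniformly bounded in $H^1$. Under the condition $S(u)\le S(\phi)$, closeness to $\OO$ in $L^2$ implies closeness in $H^1$. Indeed, if $u_k\to\phi$ in $L^2$, the potential energies converge, and so $\limsup\norm{\partial_xu_k}_{L^2}\le\norm{\phi_x}_{L^2}$.

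Apply Theorem \ref{t:above}(1) with a sufficiently small radius, and let $J=[t_1,t_2]$ be the convex hull of the times at which $d\le\eta'$. This interval is compact, because $u$ scatters, and it may be empty. We have $\norm r\le\eta$ on $J$. By \eqref{outer} and its time reversal,
\[
\int_\R\norm u_{L^\infty}^6dt\le(1+C\eta)\phi(0)^6|J|+C_\eta .
\]

On $J$ the function $b$ is strictly decreasing. Let $t_0$ be the point of $J$ where $|b|$ is smallest. If $t_0<t_2$, then $b<0$ on $(t_0,t_2]$. Put $B(t)=-\int_{t_0}^tb$. Integrating the second equation in \eqref{odes}, and using $|b(t_0)|\le|b(t)|\lesssim|\lambda(t)|+\epsilon$, we get
\begin{equation}\label{lamB}
\lambda(t)=\lambda(t_0)-B(t)+O\big(\eta^{1/2}(|\lambda(t)|+\epsilon)\big).
\end{equation}
Since $\lambda(t_0)\le C\epsilon$, this gives $B\le(1+C\eta^{1/2})|\lambda|+C\epsilon$. Hence
\[
\ddot B\ge(1-C\eta^{1/2})\Big(\frac\epsilon{2A}+\kappa B^2\Big),\qquad B(t_0)=0,\qquad\dot B\ge0 .
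\]
Multiplying by $\dot B$ and integrating, we obtain $t_2-t_0\le(1+C\eta^{1/2})T_\epsilon$. The same bound holds for $t_0-t_1$ by time reversal.

For the lower bound, take $u(0)=(1-\epsilon/M_*)^{1/2}\phi$. Since $\inner{L_+\phi}\phi<0$, we have $S(u)<S(\phi)$ for small $\epsilon$. Also $b(0)=0$ and $\lambda(0)=O(\epsilon)$. As $u$ scatters, there is a first time $t_2>0$ at which $\norm r=\eta$. Now \eqref{lamB}, with $t_0=0$, gives $|\lambda|\le(1+C\eta^{1/2})B+C\epsilon$. Therefore
\[
\ddot B\le(1+C\eta^{1/2})\Big(\frac\epsilon{2A}+\kappa B^2\Big),\qquad B(0)=\dot B(0)=0,\qquad B(t_2)\gtrsim\eta,
\]
where the last bound uses \eqref{sizes}. The part of the integral \eqref{Teps} over $B\gtrsim\eta$ is bounded independently of $\epsilon$. Hence $t_2\ge(1-C\eta^{1/2})T_\epsilon-C_\eta$. Since $u(-t)=\overline{u(t)}$, we have $\norm{u(t)}_{L^\infty}^6\ge(1-C\eta)\phi(0)^6$ on $[-t_2,t_2]$. Letting $\epsilon\to0$ and then $\eta\to0$ proves Theorem \ref{t:life}. \qed

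\section{Conclusions and Discussion of Future Work}\label{s:concl}

The dispersive regime observed in \cite{MRS} does end in scattering, for all data below the minimal mass. At the minimal mass, the orbit $\lambda=-6/(\kappa t^2)$ of the reduced equation $\ddot\lambda=-\kappa\lambda^2$ corresponds to exactly one solution of the full equation, up to symmetries. Slightly above the minimal mass, scattering and trapping are the only outcomes.

We have not shown that a trapped solution with $M(u)>M_*$ converges to a single soliton. That part of the conjecture of \cite{MRS} depends on radiation damping, which \eqref{mono} does not detect. We also do not know whether Theorem \ref{t:life} remains true when the action constraint is replaced by an arbitrary energy bound.

The quantitative properties of $g$ enter only through Lemma \ref{l:elem}, so the method should apply to other one-dimensional nonlinearities for which Proposition \ref{p:pos} can be verified. In higher dimensions the cancellation of $j^2$ in Proposition \ref{p:mono} has no evident analogue.

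\appendix

\section{Details of the Elementary Estimates}\label{s:app}

We prove Lemma \ref{l:elem}. Let $s=e^\sigma$, $\tau=\tanh\sigma$ and $T=\operatorname{sech}\sigma$, so that $T^2+\tau^2=1$. Since $\Pi'=sg'$,
\[
U=\frac{2g'(s)}{3s}=\frac{T(2-\tau)}3,\qquad k(\sigma)=3\int_0^\infty e^{-3t}U(\sigma-t)\,dt .
\]
Differentiation gives
\[
3U'=T(2\tau^2-2\tau-1),\qquad3(U''+3U)=T(4+2\tau+4\tau^2-6\tau^3).
\]

\subsection{Proof of (1)}
We have $3U\le2T+|\tau|\le\sqrt5$, and $k$ is an average of $U$. Next,
\[
3U'=-T(T^2-\tau^2)-2\tau T,\qquad(T^2-\tau^2)^2+(2\tau T)^2=1.
\]
So $|3U'|\le\sqrt{T^2+1}\le\sqrt2$. The function $U'$ changes sign once, from positive to negative, and $(e^{3\sigma}k')'=3e^{3\sigma}U'$. Since $k$ is positive and tends to zero at $\pm\infty$, the function $k'$ also changes sign exactly once.

\subsection{Proof of (2)}
As $k$ is an average of translates of $U$ and $9\cdot0.542>4.87$, it suffices to show that
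\[
T(4+2\tau+4\tau^2-6\tau^3)\le4.87 .
\]
For $\tau\ge0$, we have $T(4+4\tau^2)=4T(2-T^2)\le\frac{16}3\sqrt{2/3}<4.36$ and $T\tau(2-6\tau^2)\le4/9$.

For $\tau=-x\le0$, put $Y(x)=4-2x+4x^2+6x^3$. This is positive and convex on $[0,1]$, so $Y\le Y(1/2)=4.75$ on $[0,1/2]$. On $[1/2,1]$ we use $3T\le5-4x$. With $x=\frac34+t$,
\[
(5-4x)Y(x)=14.5625-0.875\,t-t^2(21.5+58t+24t^2).
\]
The last bracket is at least $7$ when $t\ge-1/4$. The right side is therefore at most $14.5625+0.875^2/28<14.6<3\cdot4.87$.

\subsection{Proof of (3)}
The sign of $k'=3(U-k)$ is the sign of $s^2g'-3\Pi$. At $s^2=4/5$ we have $G=\frac25-\frac12\log\frac95>0.106$, and so $\Pi=\frac{16}{45}-G<0.2496$. At the same point $s^2g'=2.432/3.24>0.75$. Thus $k'>0$ there, and $k'\le0$ implies $s^2>4/5$.

The ratio $\Pi'/G'=(3+s^2)/(1+s^2)$ is decreasing, and $\Pi(0)=G(0)=0$. Hence $\Pi/G$ is decreasing. For $s^2>4/5$ we conclude that $\Pi/(2G)<0.2496/0.212<1.18$.

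\subsection{Proof of (4)}
Take $\omega=G(1)=(1-\log2)/2$, so that $s_\omega=1$ and $K(1)=\log2$. If $0<c<K(1)$, then $K-c$ changes sign once on $(0,1)$, by (1). So $s\mapsto\int_s^1(K(t)-c)\,t\,dt$ first increases and then decreases to zero. Consequently $\bar K(s_0)\ge c$ implies $\bar K\ge c$ on $[s_0,1)$.

We evaluate $\bar K$ from \eqref{timemap}, using $G(s)\le s^4/4$ at the second point below, and
\[
\log2=0.693147\ldots,\qquad\log\tfrac54=0.223143\ldots,\qquad\log\tfrac32=0.405465\ldots.
\]
This gives
\[
\bar K(0)>0.613,\quad\bar K(\sin\tfrac\pi{12})>0.639,\quad\bar K(\sin\tfrac\pi6)>0.674,\quad\bar K(\sin\tfrac\pi4)>0.692 .
\]
Therefore
\[
M_*\le M_\omega\le\frac\pi6\Big(\frac1{\sqrt{0.613}}+\frac1{\sqrt{0.639}}+\frac1{\sqrt{0.674}}+\frac3{\sqrt{0.692}}\Big)<1.226\,\pi,
\]
and $1.226^{-2}>0.665$. \qed

\end{document}
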